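\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{corollary*}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\title[Long range perturbations of symmetric spaces]{Limiting absorption and resolvent bounds for long range perturbations of symmetric spaces of any rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $-\Delta_g+V$ on a manifold whose end is asymptotic to a symmetric space of nonpositive curvature and arbitrary rank. The metric and the potential may both be long range, and only first derivatives of the metric are required to decay. Above the bottom of the spectrum of the model we prove that there are no eigenvalues, that the spectrum is purely absolutely continuous, and that the limiting absorption principle holds. The weighted resolvent grows at most exponentially in the frequency, whatever the trapping, and obeys the nontrapping bound near infinity. This extends theorems of Kato, Agmon, Simon, Burq, and Cardoso and Vodev to ends of higher rank.
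\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(X,g_0)$ be a simply connected Riemannian symmetric space of nonpositive curvature and dimension $n\ge2$, for example $\mathrm{SL}(d,\R)/\mathrm{SO}(d)$ or a product of hyperbolic and Euclidean spaces. The spectrum of $-\Delta_{g_0}$ is $[|\rho|^2,\infty)$, where $\rho$ is half the sum of the positive restricted roots, counted with multiplicity. Fix $o\in X$ and let $r$ be the distance to $o$.

Let $(M,g)$ be a smooth connected Riemannian manifold without boundary. Suppose that the complement of a relatively compact open set $M_0$ is identified with $\{r\ge r_0\}\subset X$, where $r_0\ge1$, and put $r=r_0$ on $M_0$. We consider
\[
P=-\Delta_g+V,\qquad V=V_L+V_S,
\]
where $V_L,V_S\in L^\infty(M;\R)$ and $V_L$ is locally Lipschitz. Let $\mu>0$ be a nonincreasing function on $(0,\infty)$ that tends to zero at infinity. For $r> r_0$ we assume
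\begin{gather}
|g-g_0|+r|\nabla^0g|\le\mu(r),\label{hyp g}\\
|V_L|+r|V_S|\le\mu(r),\qquad r\,g^{-1}(dr,dV_L)\le\mu(r).\label{hyp V}
\end{gather}
The norms and the connection $\nabla^0$ in \eqref{hyp g} are those of $g_0$. The last condition in \eqref{hyp V} is one-sided, and for $g=g_0$ it reads $r\partial_rV_L\le\mu$. The metric $g$ is complete, so $P$ is self-adjoint on the domain of $\Delta_g$, which lies in $H^1\cap H^2_{\rm loc}$. Translating compactly supported approximate eigenfunctions of $\Delta_{g_0}$ to infinity shows that the spectrum of $P$ contains $[|\rho|^2,\infty)$.

Our aim is to determine the nature of this spectrum and to bound the resolvent on it. The first result is a lower bound for solutions on the spheres $S_t=\{r=t\}$.

\begin{theorem}\label{t1}
Assume \eqref{hyp g} and \eqref{hyp V}, and let $\lambda>|\rho|^2$. Suppose that near infinity $u$ belongs to $H^2_{\rm loc}$ and satisfies
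\begin{equation}\label{ineq}
|(P-\lambda)u|\le r^{-1}\mu(r)(|u|+|\nabla u|).
\end{equation}
Then either $u=0$ near infinity, or
\begin{equation}\label{growth}
\lim_{t\to\infty}t^{a}\int_{S_t}(|u|^2+|\nabla u|^2)=\infty\qquad\text{for every }a>0.
\end{equation}
In particular, $P$ has no eigenvalues in $(|\rho|^2,\infty)$.
\end{theorem}

Our main result concerns the resolvent.

\begin{theorem}\label{t2}
Assume \eqref{hyp g} and \eqref{hyp V} with $\mu(r)=O(r^{-\delta})$ for some $\delta>0$. Fix $s>1/2$ and $k_0>0$. There are $C,R_1>0$ such that, for $z=|\rho|^2+k^2+i\varepsilon$ with $k\ge k_0$ and $0<|\varepsilon|\le1$,
\begin{gather}
\|r^{-s}(P-z)^{-1}r^{-s}\|_{L^2\to H^1}\le e^{Ck},\label{full}\\
\|r^{-s}\mathbf 1_{r\ge R_1}(P-z)^{-1}\mathbf 1_{r\ge R_1}r^{-s}\|_{L^2\to L^2}\le C/k.\label{ext}
\end{gather}
The spectrum of $P$ in $(|\rho|^2,\infty)$ is purely absolutely continuous.

If also $|\nabla V_L|=O(r^{-1-\delta})$, then $z\mapsto r^{-s}(P-z)^{-1}r^{-s}$ extends continuously, in the operator norm on $L^2$, from each of the half-planes $\pm\imag z>0$ to $(|\rho|^2,\infty)$.
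\end{theorem}

Kato's theory of smooth operators turns these bounds into statements about evolution equations.

\begin{corollary*}
{\rm(a)} If $(M,g)=(X,g_0)$ and $V=O(r^{-1-\delta})$, then the wave operators for $P$ and $-\Delta_{g_0}$ exist, and their range is the spectral subspace of $P$ for $(|\rho|^2,\infty)$.

{\rm(b)} Under the hypotheses of \eqref{full}, if $f\in H^1$ has spectral support in $[|\rho|^2+k_0^2,\infty)$, then
\[
\frac1T\int_0^T\|r^{-s}e^{it\sqrt P}f\|_{L^2}^2\,dt\le\frac{C}{(\log T)^2}\|f\|_{H^1}^2,\qquad T\ge2.
\]
\end{corollary*}

The point of these results is that the rank of $X$ is unrestricted. To our knowledge, a limiting absorption principle for long range perturbations of a general symmetric space has not been proved before, even for $g=g_0$.

Neither the decay rate nor the range of energies in Theorem \ref{t1} can be improved in general. Let $X=G/K$ with $G$ complex semisimple, and let $J$ be the Jacobian of $\exp_o$. Multiplication by $J^{-1/2}$ maps the radial functions in $L^2(\R^n)$ isometrically into $L^2(X)$, and it intertwines $-\Delta_{\R^n}$ with $-\Delta_{g_0}-|\rho|^2$ \cite[Chapter II, \S3]{he84}. Hence the radial Wigner--von Neumann potentials on $\R^n$ (see \cite{frsi17}), which are $O(r^{-1})$, produce embedded eigenvalues on $X$. If $n\ge5$ and $y$ is a smooth positive radial function equal to $r^{2-n}$ near infinity, then $V=y^{-1}\Delta_{\R^n}y\in C_0^\infty$ produces the eigenvalue $|\rho|^2$.

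On $\R^n$, the absence of positive eigenvalues is due to Kato \cite{ka59}, Simon \cite{si69} and Agmon \cite{ag70}. For the limiting absorption principle see Ikebe and Sait\=o \cite{iksa72} and Agmon \cite{ag75}. Exponential resolvent bounds with no assumption on trapping go back to Burq \cite{bu98}, and the exterior bound to Cardoso and Vodev \cite{cavo02}. See also \cite{da14,rota15,gash22}. For ends of Euclidean or hyperbolic type there is an extensive theory, including the work of Mazzeo \cite{ma91}, Kumura \cite{ku13}, and Ito and Skibsted \cite{itsk13,itsk20}.

In higher rank, attention has centered on the unperturbed Laplacian. Mazzeo and Vasy \cite{mava05} and Strohmaier \cite{st05} continued its resolvent across the spectrum. Kaizuka \cite{kai14,kai19} proved weighted resolvent estimates for it and developed its stationary scattering theory. Weich and Wolf \cite{wewo23} excluded tempered joint eigenvalues on a class of locally symmetric spaces of infinite volume. These arguments use the exact symmetry.

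The difficulty in higher rank is that the mean curvature of $S_r$ has different limits in different directions, so that its tangential gradient is of order exactly $r^{-1}$. The limiting absorption principles of \cite{ku13,itsk20} require either a constant limit or faster decay of this gradient. Two earlier results do bear on special cases. The one-sided condition on an effective potential in \cite{cavo02} holds for some unperturbed ends of higher rank, such as those of complex groups. However, it involves more derivatives of the metric than \eqref{hyp g} controls, and the estimates there are for large $k$. The criterion of \cite{itsk13} excludes eigenvalues above an energy determined by $|\nabla\Delta r^2|$. For $g=g_0$, that criterion together with Lemma \ref{l:model} below should give another proof of the last assertion of Theorem \ref{t1}.

Our proof rests on the inequality $|\nabla\Delta r^2|\le4|\rho|$ on $X$, whose constant matches the bottom of the spectrum exactly. As in \cite{itsk13}, we handle the gradient of the mean curvature by the Cauchy--Schwarz inequality. We then show that the angular part of $-\Delta-|\rho|^2$ is almost nonnegative and almost decreasing in $r$. A holonomy argument shows that these properties survive long range perturbations of the metric.

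They allow us to prove a Carleman estimate by the spherical energy method of \cite{ka59,cavo02,da14}. As in Galkowski and Shapiro \cite{gash22}, we prescribe the logarithmic derivative of the weight and use the positivity of the energy to bring the derivative of the phase down to zero at a finite radius. Both theorems follow from this estimate. We do not address the behavior of the resolvent as $k\to0$.

\section{Notation and preliminary calculations}

Primes denote derivatives of functions of $r$. The symbol $\nabla_T$ denotes the gradient along $S_r$, and $\Delta_T$ the Laplacian of $S_r$. Unless stated otherwise, $r$ is large.

We begin with the model metric $g_0$. Let $\mathfrak a\subset T_oX$ be tangent to a maximal flat, and let $\ell=\dim\mathfrak a$. Sums over $\alpha$ run over the positive restricted roots, with multiplicities $m_\alpha$, so that $2\rho=\sum m_\alpha\alpha$. An isometry fixing $o$ carries any given point to a point $\exp_oH$, with $H$ in the closed positive Weyl chamber and $r=|H|$.

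The curvature operator along a geodesic is parallel, so the Jacobi equation can be solved explicitly. The principal curvatures of $S_r$ at $\exp_oH$ are $r^{-1}$, with multiplicity $\ell-1$, and $r^{-1}\alpha(H)\coth\alpha(H)$, with multiplicity $m_\alpha$. Thus
\begin{equation}\label{hess0}
r^{-1}g_0\le\Hess_{g_0}r\le Cg_0\qquad\text{on }TS_r,\quad r\ge1.
\end{equation}
Put
\begin{equation}\label{h}
b_0=\tfrac12\Delta_{g_0}r,\qquad h=rb_0=\tfrac14\Delta_{g_0}r^2-\tfrac12=\tfrac12\Big(\ell-1+\sum m_\alpha\alpha(H)\coth\alpha(H)\Big).
\end{equation}

\begin{lemma}\label{l:model}
On $X$ we have $|\nabla h|\le|\rho|$. For $r\ge1$,
\begin{equation}\label{b0}
-Cr^{-2}\le\partial_rb_0\le0,\qquad b_0^2+r^2|\nabla_Tb_0|^2\le|\rho|^2+Cr^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The function $h$ is smooth and invariant under the isometries fixing $o$. For regular $H$ its gradient is therefore tangent to the flat, and it equals $\frac12\sum m_\alpha\eta(\alpha(H))\alpha$, where
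\[
\eta(t)=\frac{d}{dt}(t\coth t)=\frac{\sinh t\cosh t-t}{\sinh^2t}\in[0,1],\qquad t>0.
\]
Let $e\in\mathfrak a$ be a unit vector, and let $e^+$ be its Weyl conjugate in the closed positive chamber. Since $\sum m_\alpha|\alpha(\cdot)|$ is Weyl invariant,
\[
dh(e)\le\tfrac12\sum m_\alpha|\alpha(e)|=\rho(e^+)\le|\rho|.
\]
Regular points are dense, so the first claim follows. Next,
\[
\partial_rb_0=-\frac1{2r^2}\Big(\ell-1+\sum m_\alpha\frac{\alpha(H)^2}{\sinh^2\alpha(H)}\Big),
\]
which gives the first part of \eqref{b0}. The second follows from $|\nabla h|^2=(b_0+r\partial_rb_0)^2+r^2|\nabla_Tb_0|^2$.
\end{proof}

We now pass to $g$. A conformal change makes $r$ a distance function again. Put
\[
q=|dr|_g^2,\qquad\gamma=qg,\qquad\nu(r)=r^{-1}\mu(r/2)+r^{-2}.
\]
Then $|dr|_\gamma=1$ and $r\nu(r)\to0$. Let $N$ be the $\gamma$-gradient of $r$. From now on, gradients, norms and integrals on the end are taken with respect to $\gamma$, unless indicated otherwise. The three metrics are uniformly equivalent there. The following lemma is proved in the Appendix.

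\begin{lemma}\label{l:pert}
There is a smooth real function $b$ such that, for large $r$,
\begin{gather}
|\gamma-g_0|+|q-1|+|b-b_0|\le Cr\nu,\label{p1}\\
|dq|+|Nb|+|\Delta_\gamma r-2b|\le C\nu,\label{p2}\\
\Hess_\gamma r\ge(r^{-1}-C\nu)\gamma\quad\text{on }TS_r,\label{p3}\\
b^2+r^2|\nabla_Tb|^2\le|\rho|^2+Cr\nu.\label{p4}
\end{gather}
\end{lemma}

Define
\begin{equation}\label{ALZ}
A=N+b,\qquad\Lambda=-\Delta_T+b^2-|\rho|^2,\qquad Z=q^{-1}(z-V_L)-|\rho|^2.
\end{equation}
We have $\Delta_gu=q\Delta_\gamma u-\frac{n-2}2\gamma(\nabla q,\nabla u)$ and $\Delta_\gamma=N^2+(\Delta_\gamma r)N+\Delta_T$. By \eqref{hyp V} and \eqref{p2}, it follows that
\begin{equation}\label{polar}
q^{-1}(P-z)=-A^2+\Lambda-Z+\mathcal R,\qquad|\mathcal Ru|\le C\nu(|u|+|\nabla u|),
\end{equation}
where $\mathcal R$ does not depend on $z$.

The norm and inner product of $L^2(S_r)$ are written $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, with no subscript. We also put $\|u\|_1^2=\|u\|^2+\|\nabla_Tu\|^2$. By \eqref{p2} and the first variation of area,
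\begin{equation}\label{area}
\frac{d}{dr}\int_{S_r}\Psi=\int_{S_r}\big(N+2b+O(\nu)\big)\Psi.
\end{equation}
In particular, if $W$ is real and locally Lipschitz, then
\begin{equation}\label{dW}
\langle Wu,u\rangle'=2\real\langle Wu,Au\rangle+\langle(NW+O(\nu)W)u,u\rangle.
\end{equation}

The next lemma contains the two properties of $\Lambda$ that we need. In rank two or more, the potential $b^2-|\rho|^2$ is in general negative and does not tend to zero, so \eqref{pos} is not a pointwise inequality.

\begin{lemma}\label{l:Lambda}
For smooth $u$ and large $r$,
\begin{gather}
\langle\Lambda u,u\rangle'\le2\real\langle\Lambda u,Au\rangle-r^{-1}\langle\Lambda u,u\rangle+C\nu\|u\|_1^2,\label{mono}\\
\langle\Lambda u,u\rangle\ge-Cr\nu\|u\|_1^2.\label{pos}
\end{gather}
\end{lemma}

\begin{proof}
In coordinates given by the flow of $N$, the derivative of the metric on $S_r$ is $2\Hess_\gamma r$. Hence
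\begin{align*}
(N+2b)|\nabla_Tu|^2={}&2\real\gamma(\nabla_TAu,\nabla_T\bar u)\\
&-2\Hess_\gamma r(\nabla_Tu,\nabla_T\bar u)-2\real\big(u\,\gamma(\nabla_Tb,\nabla_T\bar u)\big).
\end{align*}
The last term is at most $r^{-1}|\nabla_Tu|^2+r|\nabla_Tb|^2|u|^2$. By \eqref{p3} and \eqref{p4}, the second line is therefore at most
\[
-r^{-1}\big(|\nabla_Tu|^2+(b^2-|\rho|^2)|u|^2\big)+C\nu(|\nabla_Tu|^2+|u|^2).
\]
Now use \eqref{area}, and then \eqref{dW} with $W=b^2-|\rho|^2$, for which $NW=O(\nu)$. This proves \eqref{mono}.

We prove \eqref{pos} first for $\gamma=g_0$ and $b=b_0$. In this case \eqref{area} and \eqref{dW} have no error terms. By \eqref{hess0} and \eqref{b0}, the error in \eqref{mono} improves to $Cr^{-2}\|u\|^2$.

Given $u$ on $S_r$ with $\|u\|=1$, extend it to the spheres $S_t$, $r\le t\le2r$, by solving $Au=0$. Then $\|u\|=1$ on each $S_t$. Let $y(t)$ be the value of $\langle\Lambda u,u\rangle$ on $S_t$. We have $(ty)'\le C/t$, so
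\begin{equation}\label{y}
ty(t)\le ry(r)+C,\qquad r\le t\le2r.
\end{equation}
Fix a real $\chi_0\in C_0^\infty(1,2)$ with $\int\chi_0^2\,dt/t=1$, and put $\chi(t)=\chi_0(t/r)$. The radial derivative of $\chi u$ is $(\chi'-b_0\chi)u$, and $\langle b_0u,u\rangle'=\langle(\partial_rb_0)u,u\rangle\le0$. Since $-\Delta_{g_0}\ge|\rho|^2$, an integration by parts gives
\begin{align*}
0\le\int_X\big(|\nabla(\chi u)|^2-|\rho|^2|\chi u|^2\big)&=\int_r^{2r}\big((\chi')^2-(\chi^2)'\langle b_0u,u\rangle+\chi^2y\big)\,dt\\
&\le\int_r^{2r}\big((\chi')^2+\chi^2y\big)\,dt\le ry(r)+C,
\end{align*}
where the last step uses \eqref{y}. Thus $y(r)\ge-C/r$.

For general $g$, the form $\langle\Lambda u,u\rangle$ differs from the model form by $O(r\nu)\|u\|_1^2$, by \eqref{p1}. Since $r^{-1}\le r\nu$, this proves \eqref{pos}.
\end{proof}

\section{Construction of the weight and the phase}

Fix $K\ge1$, $a\in(0,1/2]$, and $\sigma\ge1$ such that
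\begin{equation}\label{sigma}
r^\sigma\nu(r)\to0\qquad\text{as }r\to\infty.
\end{equation}
We will take $\sigma=1$ for Theorem \ref{t1} and $\sigma=2s$ for Theorem \ref{t2}. Given $R>r_0$ and $\tau>0$, put $R_1=(R+3)e^{2K\tau/a}$. Define continuous functions $w$ and $\psi$ on $[R,\infty)$ by
\begin{equation}\label{wpsi}
w(R)=R^a,\quad\frac{w'}{w}=\begin{cases}ar^{-1}&r<R_1,\\ ar^{-\sigma}&r>R_1,\end{cases}\qquad
\psi=\begin{cases}\tau&r\le R+3,\\ \frac a{2K}\log(R_1/r)&R+3\le r\le R_1,\\ 0&r\ge R_1.\end{cases}
\end{equation}
For $k>0$, the phase is
\begin{equation}\label{phi}
\varphi(r)=-k\int_r^\infty\sinh\psi(t)\,dt.
\end{equation}
It is nondecreasing, has slope $k\sinh\tau$ on $[R,R+3]$, and vanishes for $r\ge R_1$. Neither $w$ nor $R_1$ depends on $k$. On $[R,R+3]$ the weight is also independent of $\tau$. If $\sigma>1$, then $w$ is bounded.

\begin{lemma}\label{l:weights}
For all sufficiently large $R$ and all $\tau,k>0$, the following hold almost everywhere on $[R,\infty)$:
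\begin{equation}\label{adm}
K(\nu+|\psi'|)\le\frac{w'}w\le\frac1{2r},\qquad|\varphi''|=|\psi'|\big(k^2+(\varphi')^2\big)^{1/2}.
\end{equation}
\end{lemma}

These relations lead to the Carleman estimate, which is proved in Section \ref{s:carl}. To state it, put
\[
e_\varphi[u]=e^{2\varphi}\big(|\nabla u|^2+(k^2+(\varphi')^2)|u|^2\big).
\]

\begin{lemma}\label{l:carl}
Fix $k_0>0$. There are $K$, $C$ and $R_*$, depending only on $P$, $\mu$ and $k_0$, with the following property. Let $R\ge R_*$ and $k\ge k_0$, and suppose that \eqref{adm} holds. Let $z=|\rho|^2+k^2+i\varepsilon$ with $\varepsilon\in\R$, and let $u\in H^2_{\rm loc}(M)$ vanish near $\{r\le R\}$. Then, for every $t>R$,
\begin{equation}\label{carl}
\int_{r<t}w'e_\varphi[u]\le C\int_{r<t}\Big(\frac{w^2}{w'}e^{2\varphi}|(P-z)u|^2+\frac{|\varepsilon|}kwe_\varphi[u]\Big)+Cw(t)\int_{S_t}e_\varphi[u].
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:weights}]
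By \eqref{sigma}, we may take $R$ so large that $K\nu\le\frac a2r^{-\sigma}$ for $r\ge R$. For $r<R_1$ we have $K|\psi'|\le a/(2r)$, and for $r>R_1$ we have $\psi'=0$. This gives the lower bound on $w'/w$. The upper bound holds because $a\le1/2$ and $\sigma\ge1$. Finally, $\varphi''=k\psi'\cosh\psi$ and $k^2+(\varphi')^2=k^2\cosh^2\psi$.
\end{proof}

\section{Carleman estimate}\label{s:carl}

In this section constants depend only on $P$, $\mu$ and $k_0$.

\begin{proof}[Proof of Lemma \ref{l:carl}]
By density and the trace theorem, we may assume that $u$ is smooth. Put $\lambda=|\rho|^2+k^2$, and let $Z$ be given by \eqref{ALZ} with $\lambda$ in place of $z$. Set
\[
U=e^\varphi u,\qquad Z_\varphi=Z+(\varphi')^2,\qquad\E=\|\nabla U\|^2+(k^2+(\varphi')^2)\|U\|^2.
\]
Then $\E$ is comparable to $\int_{S_r}e_\varphi[u]$, with absolute constants. If $R_*$ is large, then \eqref{hyp V}, \eqref{p1} and \eqref{p2} give, for $r\ge R_*$,
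\begin{equation}\label{Z}
\tfrac12k^2\le Z\le2k^2,\qquad NZ\ge-C\nu k^2.
\end{equation}
Conjugating \eqref{polar} by $e^\varphi$, we find
\begin{equation}\label{conj}
(A^2-\Lambda+Z_\varphi)U=2\varphi'AU+\varphi''U+e^\varphi\mathcal Ru-q^{-1}e^\varphi(P-\lambda)u.
\end{equation}

Consider the spherical energy
\[
F(r)=\|AU\|^2-\langle\Lambda U,U\rangle+\langle Z_\varphi U,U\rangle.
\]
It is locally Lipschitz, and $|F|\le C\E$. By \eqref{dW}, \eqref{mono} and \eqref{Z},
\[
F'\ge2\real\langle(A^2-\Lambda+Z_\varphi)U,AU\rangle+r^{-1}\langle\Lambda U,U\rangle+2\varphi'\varphi''\|U\|^2-C\nu\E.
\]
Insert \eqref{conj}. The term $4\varphi'\|AU\|^2$ is nonnegative. The terms containing $\varphi''$ are $O(|\psi'|)\E$ by \eqref{adm}, and $\|e^\varphi\mathcal Ru\|\le C\nu\E^{1/2}$. With $\beta=w'/w$, we obtain
\begin{equation}\label{Fprime}
\begin{split}
F'+\beta F\ge{}&\beta\big(\|AU\|^2+\langle Z_\varphi U,U\rangle\big)+(r^{-1}-\beta)\langle\Lambda U,U\rangle\\
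&-C(\nu+|\psi'|)\E-C\|e^\varphi(P-\lambda)u\|\,\E^{1/2}.
\end{split}
\end{equation}

Choose $\theta\in(0,1]$ with $\theta|\rho|^2\le k_0^2/4$. By \eqref{adm}, $0\le r^{-1}-\beta-\theta\beta\le r^{-1}$. Hence \eqref{pos} gives
\[
(r^{-1}-\beta)\langle\Lambda U,U\rangle\ge\theta\beta\langle\Lambda U,U\rangle-C\nu\E\ge\beta\big(\theta\|\nabla_TU\|^2-\tfrac14k^2\|U\|^2\big)-C\nu\E.
\]
Also $Z_\varphi\ge\frac12k^2+(\varphi')^2$ and $\|NU\|\le\|AU\|+C\|U\|$. Thus the right side of the first line of \eqref{Fprime} is at least $4c\beta\E-C\nu\E$, for some $c>0$.

We now fix $K$ so large that, by \eqref{adm}, all the terms of size $(\nu+|\psi'|)\E$ together are at most $2c\beta\E$. Multiplying by $w$ gives
\[
(wF)'\ge2cw'\E-Cw\|e^\varphi(P-\lambda)u\|\,\E^{1/2}.
\]
Finally, $(P-\lambda)u=(P-z)u+i\varepsilon u$ and $\|U\|\le k^{-1}\E^{1/2}$. Therefore
\[
(wF)'\ge cw'\E-C\frac{w^2}{w'}\|e^\varphi(P-z)u\|^2-C\frac{|\varepsilon|}kw\E.
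\]
Integrate from $R$ to $t$, using $F(R)=0$ and $F(t)\le C\E(t)$. Since $|dr|_\gamma=1$, the coarea formula yields \eqref{carl}.
\end{proof}

\section{Growth of solutions and resolvent estimates}

In this section $K$ is the constant of Lemma \ref{l:carl}. We let $\chi$ be a smooth function of $r$, with values in $[0,1]$, that vanishes near $\{r\le R\}$ and equals one near $\{r\ge R+1\}$. We write $\omega=\{R+2<r<R+3\}$.

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that \eqref{growth} fails for some exponent. After decreasing that exponent, we find $a\in(0,1/2]$ and $t_j\to\infty$ with
\begin{equation}\label{tj}
t_j^a\int_{S_{t_j}}(|u|^2+|\nabla u|^2)\to0.
\end{equation}
Take $k=k_0=(\lambda-|\rho|^2)^{1/2}$, $\varepsilon=0$ and $\sigma=1$, so that $w=r^a$. Apply \eqref{carl} to $\chi u$. By \eqref{ineq},
\[
|(P-\lambda)\chi u|\le C\nu\big(|\chi u|+|\nabla(\chi u)|\big)+C_R\mathbf 1_{R<r<R+1}(|u|+|\nabla u|).
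\]
We have $\nu^2w^2/w'=(r\nu/a)^2w'$. So for all large $R$, independently of $\tau$ and $t$, the first term can be absorbed into the left side of \eqref{carl}.

Now let $t=t_j\to\infty$. The boundary term tends to zero by \eqref{tj}, since $\varphi=0$ near infinity. We are left with
\[
\int_\omega e^{2\varphi}|u|^2\le C_R\int_{R<r<R+1}e^{2\varphi}(|u|^2+|\nabla u|^2),
\]
where $C_R$ does not depend on $\tau$. Since $\varphi(R+2)-\varphi(R+1)=k\sinh\tau$, letting $\tau\to\infty$ shows that $u=0$ on $\omega$. This holds for every large $R$, so $u$ vanishes near infinity.

An eigenfunction of $P$ belongs to $H^1(M)$, so it violates \eqref{growth} with $a=1$. If its eigenvalue exceeds $|\rho|^2$, it therefore vanishes near infinity. It then vanishes identically, by unique continuation for $-\Delta_g+V$ with bounded $V$ \cite{ar57}.
\end{proof}

For the compact part of $M$ we use interior propagation of smallness, in the following form. Let $L$ be the sum of the Laplacian of a smooth Riemannian manifold and a bounded potential. Let $\Omega$ be a connected, relatively compact open set. Let $\Omega_1\Subset\Omega$ and $\Omega_2\subset\Omega$ be open and nonempty. Then there are $C>0$ and $\vartheta\in(0,1)$ such that, for $v\in H^2(\Omega)$,
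\begin{equation}\label{small}
\|v\|_{H^1(\Omega_1)}\le C\big(\|v\|_{L^2(\Omega)}+\|Lv\|_{L^2(\Omega)}\big)^{1-\vartheta}\big(\|v\|_{L^2(\Omega_2)}+\|Lv\|_{L^2(\Omega)}\big)^{\vartheta}.
\end{equation}
This is the estimate of \cite[Section 5]{arrv09}, applied along finitely many coordinate charts and combined with Caccioppoli's inequality. The device of adding a variable, used next, is that of Lebeau and Robbiano \cite{lero95}.

\begin{proof}[Proof of \eqref{full} and \eqref{ext}]
Decreasing $\delta$ and $s$, we may assume that $1<2s<1+\delta\le2$. Then $\nu=O(r^{-1-\delta})$, and \eqref{sigma} holds with $\sigma=2s$. Take $a=1/2$, and fix $R$ so large that Lemmas \ref{l:weights} and \ref{l:carl} apply. The parameter $\tau$ is chosen below. Until then, constants that depend on it carry a subscript.

Let $r^sf\in L^2(M)$ and $u=(P-z)^{-1}f$. Put $B=\{r<R+3\}$, $\varphi_1=\varphi(R+1)$, and
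\begin{gather*}
I=\int_{r<R+1}(|\nabla u|^2+k^2|u|^2),\qquad J=\int_{r>R+1}w'e^{2\varphi}(|\nabla u|^2+k^2|u|^2),\\
Q=\|r^sf\|_{L^2}^2+k|\langle f,u\rangle_{L^2}|,
\end{gather*}
where $I$ and $Q$ are taken with respect to $g$. The imaginary and real parts of $\langle(P-z)u,u\rangle_{L^2}=\langle f,u\rangle_{L^2}$ give
\[
|\varepsilon|\|u\|_{L^2}^2\le|\langle f,u\rangle_{L^2}|,\qquad\|\nabla u\|_{L^2}^2\le Ck^2\|u\|_{L^2}^2+|\langle f,u\rangle_{L^2}|.
\]
As $|\varepsilon|\le1$ and $k\ge k_0$, it follows that
\begin{equation}\label{eps}
|\varepsilon|\big(\|\nabla u\|_{L^2}^2+k^2\|u\|_{L^2}^2\big)\le Ck^2|\langle f,u\rangle_{L^2}|.
\end{equation}

Apply \eqref{carl} to $\chi u$, for which $(P-z)\chi u=\chi f+[P,\chi]u$. Since $w$ is bounded and $u\in H^1$, the boundary term tends to zero along a sequence $t\to\infty$. Using \eqref{eps}, $\varphi\le0$ and $\varphi'\le k\sinh\tau$, we get
\begin{equation}\label{J}
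J\le Ce^{2\varphi_1}I+C_\tau Q.
\end{equation}

To bound $I$, apply \eqref{small} on $\R\times M$ to $L=\partial_t^2-P$ and $v=e^{t\sqrt z}u$. Take
\[
\Omega=(-1,1)\times B,\qquad\Omega_1=(-\tfrac12,\tfrac12)\times\{r<R+1\},\qquad\Omega_2=(-1,1)\times\omega.
\]
Here $Lv=-e^{t\sqrt z}f$ and $|\sqrt z|\le Ck$. By Young's inequality, for every $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{I}
I\le\eta\|u\|_{L^2(B)}^2+e^{C_\eta k}\big(\|u\|_{L^2(\omega)}^2+\|f\|_{L^2(B)}^2\big).
\end{equation}
On the other hand,
\[
\|u\|_{L^2(B)}^2\le C(I+e^{-2\varphi_1}J),\qquad\|u\|_{L^2(\omega)}^2\le Ce^{-2k\sinh\tau}e^{-2\varphi_1}J.
\]
Combining these with \eqref{J} and \eqref{I}, we arrive at
\[
I\le C\big(\eta+e^{(C_\eta-2\sinh\tau)k}\big)\big(I+C_\tau e^{-2\varphi_1}Q\big)+e^{C_\eta k}\|f\|_{L^2(B)}^2.
\]
Choose $\eta$ small, and then $\tau$ large, so that the coefficient of $I$ on the right is at most $1/2$ for every $k\ge k_0$. This also fixes $R_1$. Using \eqref{J} once more,
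\[
e^{2\varphi_1}I+J\le CQ+e^{Ck}\|f\|_{L^2(B)}^2.
\]
Now $w'\ge r^{-2s}/C$ and $\varphi\ge-Ck$, while $\varphi=0$ for $r\ge R_1$. Hence
\begin{equation}\label{final}
e^{-Ck}\|r^{-s}u\|_{H^1}^2+k^2\|\mathbf 1_{r\ge R_1}r^{-s}u\|_{L^2}^2\le C\|r^sf\|_{L^2}^2+Ck|\langle f,u\rangle_{L^2}|+e^{Ck}\|f\|_{L^2(B)}^2.
\end{equation}

The bound $|\langle f,u\rangle_{L^2}|\le\|r^sf\|_{L^2}\|r^{-s}u\|_{L^2}$ turns \eqref{final} into \eqref{full}. If $f$ is supported in $\{r\ge R_1\}$, then the last term of \eqref{final} vanishes and $|\langle f,u\rangle_{L^2}|\le\|r^sf\|_{L^2}\|\mathbf 1_{r\ge R_1}r^{-s}u\|_{L^2}$. This gives \eqref{ext}.
\end{proof}

By \eqref{full} and Stone's formula, the spectral measure of $r^{-s}f$, for $f\in L^2$, has a locally bounded density on $(|\rho|^2,\infty)$. Such vectors are dense in $L^2$, so the spectrum there is purely absolutely continuous.

\begin{proof}[Proof of the Corollary]
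(a) Take $2s=1+\delta$. By \eqref{full}, the operator $r^{-s}$ is Kato smooth for both $P$ and $-\Delta_{g_0}$ on each compact subinterval of $(|\rho|^2,\infty)$. Since $r^{2s}V$ is bounded, the local wave operators exist in both directions on each such interval \cite[Theorems XIII.30 and XIII.31]{resi78}. The spectrum of $-\Delta_{g_0}$ is absolutely continuous, so letting the intervals exhaust $(|\rho|^2,\infty)$ proves the claim.

(b) Let $L_0=(|\rho|^2+k_0^2)^{1/2}$ and $L>L_0$. By \eqref{full} and Stone's formula,
\[
\|r^{-s}\mathbf 1_{\mathcal I}(\sqrt P)\|_{L^2\to L^2}^2\le e^{CL}|\mathcal I|\qquad\text{for all intervals }\mathcal I\subset[L_0,L].
\]
Put $f_L=\mathbf 1_{[L_0,L]}(\sqrt P)f$. By Kato's characterization of smoothness \cite[Theorem XIII.25]{resi78},
\[
\int_\R\|r^{-s}e^{it\sqrt P}f_L\|_{L^2}^2\,dt\le2\pi e^{CL}\|f\|_{L^2}^2.
\]
Also $\|f-f_L\|_{L^2}\le CL^{-1}\|f\|_{H^1}$. For large $T$, choose $L$ with $e^{CL}=T^{1/2}$. For bounded $T$ the claim is trivial.
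\end{proof}

\section{Boundary values of the resolvent}

It remains to prove the last assertion of Theorem \ref{t2}. We follow the classical route through a radiation condition, as in \cite{iksa72,itsk20}. By taking adjoints, it suffices to treat $\imag z>0$. As before, we may assume $1<2s<1+\delta\le2$.

Let $\real z$ range over a compact subset of $(|\rho|^2,\infty)$, and let $0\le\varepsilon=\imag z\le1$. Let $\zeta=\zeta_z$ be the principal square root of the function $Z$ in \eqref{ALZ}. Since now $|\nabla V_L|=O(r^{-1-\delta})$, there are $R$ and $c>0$ such that, on $\{r\ge R\}$,
\begin{equation}\label{zeta}
\real\zeta\ge c,\qquad|\zeta|\le C,\qquad|\nabla\zeta|\le Cr^{-1-\delta},\qquad\imag\zeta=\frac{\varepsilon}{2q\real\zeta}.
\end{equation}

\begin{lemma}\label{l:rad}
If $\varepsilon>0$ and $u=(P-z)^{-1}f$, then
\begin{equation}\label{rad}
\|r^{s-1}(A-i\zeta)u\|_{L^2(r>R)}\le C\|r^sf\|_{L^2},
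\end{equation}
with $C$ independent of $z$.
\end{lemma}

\begin{proof}
Put
\[
v=(A-i\zeta)u,\qquad\E=\|u\|^2+\|\nabla u\|^2,\qquad F=\|v\|^2-\langle\Lambda u,u\rangle.
\]
By \eqref{polar} and \eqref{zeta},
\[
Av=-i\zeta v+\Lambda u+G,\qquad|G|\le C|f|+Cr^{-1-\delta}(|u|+|\nabla u|).
\]
In integrated form, \eqref{dW} extends to $H^1_{\rm loc}$ and \eqref{mono} to $H^2_{\rm loc}$, by density. Since $\imag\zeta\ge0$, they give
\[
F'\ge2\real\langle\Lambda u,-i\zeta u\rangle+r^{-1}\langle\Lambda u,u\rangle-Cr^{-1-\delta}\E-C\|f\|\|v\|.
\]
Integrating by parts on $S_r$,
\[
\real\langle\Lambda u,-i\zeta u\rangle=\int_{S_r}(\imag\zeta)\big(|\nabla_Tu|^2+(b^2-|\rho|^2)|u|^2\big)+O(r^{-1-\delta})\E.
\]
By \eqref{zeta}, \eqref{p1} and \eqref{hyp V}, the function $\imag\zeta$ differs by $O(\varepsilon r^{-\delta})$ from a constant in $[0,C\varepsilon]$. So by \eqref{pos}, the last integral is at least $-C\varepsilon r^{-\delta}\E$.

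Put $p=2s-1\in(0,\delta)$. In $(r^pF)'$, the coefficient of $\langle\Lambda u,u\rangle$ is $(1-p)r^{p-1}>0$, and we may use \eqref{pos} again. The result is
\[
(r^pF)'\ge\tfrac p2r^{p-1}\|v\|^2-C(r^{p-1-\delta}+\varepsilon)\E-Cr^{p+1}\|f\|^2.
\]
Integrate over $(R,\infty)$. Since $u\in H^1$, we have $\liminf_{r\to\infty}r^p|F|=0$. Each of the remaining terms is at most $C\|r^sf\|_{L^2}^2$. For $\int r^{p-1-\delta}\E\,dr$, use \eqref{full} with the exponent $\min(s,(1+\delta-p)/2)>1/2$. For $\varepsilon\int\E\,dr$, use \eqref{eps} and \eqref{full}. For $|F(R)|$, use \eqref{full}, interior elliptic regularity and the trace theorem.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t2}]
Fix $\lambda>|\rho|^2$. Call $u\in H^2_{\rm loc}(M)$ \emph{outgoing} if $r^{s-1}(A-i\zeta_\lambda)u$ is square integrable near infinity.

We first show that an outgoing solution of $(P-\lambda)u=0$ vanishes. Green's formula for $g$ on $\{r<t\}$, written in terms of $\gamma$, gives
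\[
\imag\int_{S_t}q^{1-n/2}\,\bar u\,Nu=0.
\]
Since $b$ is real and $\zeta_\lambda\ge c$, this implies $\|u\|\le C\|(A-i\zeta_\lambda)u\|$ on every large sphere. Hence $r^{s-1}u\in L^2$. By Caccioppoli's inequality, $r^{s-1}\nabla u\in L^2$ as well. So \eqref{growth} fails for $a=2s-1$, and $u=0$ by Theorem \ref{t1} and unique continuation.

Now let $z_j\to\lambda$ with $\imag z_j>0$, and suppose that $r^sf_j\rightharpoonup r^sf$ weakly in $L^2$. Put $u_j=(P-z_j)^{-1}f_j$. By \eqref{full} with an exponent in $(1/2,s)$, and by Rellich's compactness theorem, the sequence $r^{-s}u_j$ is precompact in $L^2$. By \eqref{rad}, every limit point has the form $r^{-s}u$, with $u$ an outgoing solution of $(P-\lambda)u=f$. Such a solution is unique. Thus $r^{-s}u_j$ converges in $L^2$, and its limit depends only on $\lambda$ and $f$.

Write $\mathcal G(z)=r^{-s}(P-z)^{-1}r^{-s}$. If $\mathcal G(z)$ had no limit in norm as $z\to\lambda$, there would be $z_j,\tilde z_j\to\lambda$ and unit vectors $y_j$ with $\|(\mathcal G(z_j)-\mathcal G(\tilde z_j))y_j\|_{L^2}$ bounded away from zero. Passing to a weakly convergent subsequence of $y_j$ contradicts the preceding paragraph. The limit therefore exists at every $\lambda$, along any approach from the upper half-plane. It follows that the extension is continuous.
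\end{proof}

\appendix
\section{Long range metrics on a symmetric space}

Here we prove Lemma \ref{l:pert}. Norms and Hessians are those of $g_0$ unless marked otherwise. Because $\Hess r$ does not decay, differentiating $q$ directly gives only $dq=O(\mu)$, which is too large by a factor of $r$. We recover this factor from the fact that a slowly varying tensor is pointwise close to a parallel one.

Let $E_1,\dots,E_m$ be a pointwise orthonormal basis of the space of parallel symmetric contravariant $2$-tensors on $X$.

\begin{lemma}\label{l:hol}
{\rm(a)} There are $C,L>0$ such that, for every $x\in X$ and every smooth symmetric contravariant $2$-tensor $T$ on the ball $B(x,L)$,
\[
\Big|T-\sum_j(T\cdot E_j)E_j\Big|(x)\le C\sup_{B(x,L)}|\nabla^0T|.
\]
{\rm(b)} On $\{r\ge1\}$, the functions $e_j=E_j(dr,dr)$ and $s_j=E_j\cdot\Hess r$ are bounded, and $|de_j|+|ds_j|\le C/r$.
\end{lemma}

\begin{proof}
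(a) A tensor at $o$ is the value of a parallel tensor exactly when it is fixed by parallel transport around every loop based at $o$. The space of tensors at $o$ is finite dimensional, so finitely many loops suffice. Let $\Pi_1,\dots,\Pi_l$ be their transport maps, and choose $L$ so that the loops lie in $B(o,L)$. The seminorms
\[
\Big|T-\sum_j(T\cdot E_j)E_j\Big|\qquad\text{and}\qquad\sum_i|\Pi_iT-T|
\]
on tensors at $o$ have the same kernel, and so they are equivalent. Moreover, $|\Pi_iT(o)-T(o)|$ is at most the length of the $i$th loop times $\sup_{B(o,L)}|\nabla^0T|$. This proves the claim at $o$. It holds at every point, with the same constants, because $X$ is homogeneous.

(b) A parallel symmetric tensor has constant eigenvalues and parallel eigenspaces. By de Rham's theorem, it is a linear combination of inverse metrics of factors $X_1$ in splittings $X=X_1\times X_2$. It suffices to treat one such inverse metric $E$.

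The factor $X_1$ is again a symmetric space of nonpositive curvature. Let $r_1$ be the distance in $X_1$ to the projection of $o$, and let $h_1$ be the function \eqref{h} for $X_1$. From $r^2=r_1^2+r_2^2$ and $\Hess(r^2/2)=r\Hess r+dr\otimes dr$, we get
\[
E(dr,dr)=\frac{r_1^2}{r^2},\qquad E\cdot\Hess r=\frac1r\Big(2h_1+1-\frac{r_1^2}{r^2}\Big).
\]
The function $h_1$ is globally Lipschitz by Lemma \ref{l:model}; if $X_1$ is flat, it is constant. The claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:pert}]
Let $T=g^{-1}-g_0^{-1}$ and $t_j=T\cdot E_j$, and write $T=\sum t_jE_j+T^\perp$. By \eqref{hyp g} and Lemma \ref{l:hol}(a), for large $r$,
\[
|t_j|\le Cr\nu,\qquad|dt_j|+|T^\perp|+|\nabla^0T^\perp|\le C\nu.
\]
We have $q=1+\sum t_je_j+T^\perp(dr,dr)$. By Lemma \ref{l:hol}(b) and the boundedness of $\Hess r$, it follows that $q-1=O(r\nu)$ and $dq=O(\nu)$. Consequently,
\[
\gamma-g_0=O(r\nu),\qquad\nabla^0\gamma=O(\nu),\qquad N=\partial_r+O(r\nu).
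\]
The Levi-Civita connections of $\gamma$ and $g_0$ therefore differ by $O(\nu)$, and $\Hess_\gamma r=\Hess r+O(\nu)$. Together with \eqref{hess0}, this proves \eqref{p3}.

Taking the trace with respect to $\gamma^{-1}=q^{-1}(g_0^{-1}+T)$, we find $\Delta_\gamma r=2b+O(\nu)$, where we define
\[
b=q^{-1}\Big(b_0+\tfrac12\sum_jt_js_j\Big).
\]
By \eqref{b0}, the function $b_0$ is bounded and $db_0=O(1/r)$. With Lemma \ref{l:hol}(b), this gives
\[
b-b_0=O(r\nu),\qquad d(b-b_0)=O(\nu).
\]
Hence $Nb=\partial_rb_0+O(\nu)=O(\nu)$, which completes the proof of \eqref{p1} and \eqref{p2}. Finally, $r|\nabla_Tb|_\gamma=r|\nabla_Tb_0|_{g_0}+O(r\nu)$, so \eqref{p4} follows from \eqref{b0}.
\end{proof}

\end{document}
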